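\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Lie}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Steady Ricci solitons with slow curvature decay via Calabi-Yau bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}
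\keywords{Steady Ricci solitons, curvature decay, K\"ahler-Ricci flow}
\subjclass[2020]{53C25, 53E30 (32Q25)}

\begin{document}

\begin{abstract}
Complete steady gradient K\"ahler-Ricci solitons are constructed whose curvature decays like $\rho^{-a}$, where $\rho$ is the distance to a point and $a$ ranges over a dense subset of $[0,1]$. Arbitrarily small exponents occur on $\C^3$. Thus the curvature decay dichotomy of Munteanu-Sung-Wang, recently shown to fail by a logarithmic factor, fails by powers, and it fails for K\"ahler solitons. It also fails when the Ricci curvature decays linearly, in contrast to a four-dimensional theorem of Chan-Zhu.
\end{abstract}

\maketitle

\section*{Introduction}

A Riemannian manifold $(M,g)$ is a \emph{steady gradient Ricci soliton} if
\begin{equation*}
\Ric=\nabla^2 y
\end{equation*}
for a function $y$, the \emph{potential}. The soliton is \emph{K\"ahler} if $g$ is a K\"ahler metric, in which case $\nabla y$ is real holomorphic. The potential will be called \emph{proper} if $y\to\infty$ at infinity. A complete soliton has \emph{decay exponent} $a$ if, for a point $o\in M$, a constant $C$ and all large $\rho$,
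\begin{equation*}
C^{-1}\rho^{-a}\le \max_{\partial B(o,\rho)}|\Rm|\le C\rho^{-a}.
\end{equation*}

The curvature of Hamilton's cigar decays exponentially. The Bryant soliton, Cao's K\"ahler solitons \cite{Cao96} and the solitons of Conlon-Deruelle \cite{CD} have exponent one. Munteanu-Sung-Wang \cite{MSW} conjectured that there are no other possibilities: if the curvature of a complete, non-Ricci-flat steady gradient soliton tends to zero, then it is comparable to $\rho^{-1}$ or to $e^{-\rho}$, see \cite[Conjecture 1.1]{CZ}. One half of this picture is correct. If the potential is proper, then faster than linear decay forces exponential decay, by results of Munteanu-Sung-Wang and Chan recalled in the introduction of \cite{CZ}. In particular no exponent $a>1$ occurs.

The conjecture itself was recently disproved by Han-Hebbar-\v{S}e\v{s}um \cite{HHS}. They show that the four-dimensional solitons of Lai \cite{Lai} decay at the rate $\rho^{-1}\log\rho$, and Xiao \cite{Xiao} obtains this rate in higher dimensions. These examples are not K\"ahler, and they miss the conjectured rate only by a logarithm. This leaves open whether the dichotomy holds on the scale of powers, and whether it holds for K\"ahler solitons. The first theorem answers both questions and determines the closure of the set of positive exponents of solitons with proper potential.

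\begin{maintheorem}\label{ThmA}
The decay exponents of complete steady gradient K\"ahler-Ricci solitons with proper potential are dense in $[0,1]$. A dense set of exponents is realised on canonical bundles of Fermat hypersurfaces.
\end{maintheorem}

The dimension of these examples is unbounded. However, slow decay needs neither high dimension nor topology.

\begin{maintheorem}\label{ThmB}
On $\C^3$ there is a sequence of complete steady gradient K\"ahler-Ricci solitons with proper potential whose decay exponents are positive and tend to zero. For every $m\ge3$ there is such a soliton on $\C^m$ with exponent in $(0,\frac14)$ for which $\nabla y$ is the Euler vector field.
\end{maintheorem}

In particular, Cao's $U(m)$-invariant soliton is not determined by its complex structure and its vector field when $m\geq 3$.

The dichotomy is known in two cases if the \emph{scalar} curvature satisfies $R\le C\rho^{-1}$. Deng-Zhu \cite{DZ} proved it for nonnegative sectional curvature, and Chan-Zhu \cite{CZ} proved it in real dimension four when the potential is proper. The latter result does not extend to all dimensions.

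\begin{maintheorem}\label{ThmC}
For $m\ge4$ the soliton on $\C^m$ in Theorem \ref{ThmB} satisfies $C^{-1}\rho^{-1}\le R$ and $|\Ric|\le C\rho^{-1}$ outside a compact set.
\end{maintheorem}

The construction begins with an explicit singular soliton on $V_0\times\C$, where $V_0=\{f=0\}$ is a Calabi-Yau cone. It comes from the Hamiltonian $2$-form ansatz of Apostolov-Cifarelli \cite{AC}. Its singular set is resolved by gluing in copies of the Calabi-Yau manifold $\{f=1\}$, in the way in which Li \cite{Li}, Conlon-Rochon \cite{CR} and Sz\'ekelyhidi \cite{Sz} produce Calabi-Yau metrics on $\C^m$. At distance $\rho$ the model forces these bubbles to have size $\rho^{a/2}$, where $a$ solves an explicit transcendental equation. Ancient Ricci flows with Ricci-flat bubbles, which are analogous to the cross-sections of these solitons, were constructed by Deruelle-Ozuch \cite{DO}. The approximate soliton is then corrected by a K\"ahler-Ricci flow with drift, for which a power of the evolving potential is a barrier.

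Only countably many exponents are obtained. Whether every $a\in(0,1)$ occurs is not decided here.

\vspace{2mm}

\textit{Structure of the paper.} Section \ref{SecFlow} shows that an approximate soliton whose error decays faster than linearly can be deformed to an exact one. Section \ref{SecGlue} builds the approximate solitons and proves the general existence result, theorem \ref{ThmGeneral}. Theorems \ref{ThmA}--\ref{ThmC} are deduced in section \ref{SecApp}.

\section{Convergence to steady solitons}\label{SecFlow}

\subsection{Preliminaries}

Let $M$ be a complex manifold of dimension $m$ with a real holomorphic vector field $X$ and a nowhere vanishing holomorphic volume form $\Omega$. Write $|\Omega|^2$ for a fixed positive multiple of $i^{m^2}\Omega\wedge\bar\Omega$, and assume that $\Lie_X|\Omega|^2=N|\Omega|^2$ for a constant $N>0$.

A K\"ahler form $\omega$ has \emph{moment map} $y$ if $X=\frac12\nabla y$. Then $JX$ is Killing, $\Lie_X\omega=\ddb y$ and $|\partial y|^2_\omega=Xy$. If $\psi$ is $JX$-invariant and $\omega+\ddb\psi>0$, then this form has moment map $y+X\psi$. Put $\Delta=\tr_\omega\ddb$ and
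\begin{equation}\label{DefF}
F=\log\frac{\omega^m}{|\Omega|^2}+y,\qquad\text{so that}\qquad XF=\Delta y+Xy-N.
\end{equation}
If $F=0$, then the Ricci form is $\ddb y$. Hence $\omega$ is a steady soliton with potential $y$, and
\begin{equation}\label{Scalar}
R=2\Delta y=2(N-Xy).
\end{equation}

The triple $(M,\omega,X)$ has \emph{bounded geometry} if every point is the centre of a local biholomorphism from a ball of fixed radius in $\C^m$, not necessarily injective, in which $\omega$ is uniformly equivalent to the Euclidean metric and all derivatives of $\omega$ and $X$ are uniformly bounded. Then $\omega$ and $X$ are complete.

\subsection{An existence theorem}

\begin{theorem}\label{ThmFlow}
Suppose that $(M,\omega_0,X)$ has bounded geometry and a proper moment map $y_0\ge1$. Suppose that the function $F_0$ in \eqref{DefF} has bounded derivatives of all orders and that $|F_0|\le Cy_0^{-\kappa}$ for some $\kappa>1$.

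Then there is a $JX$-invariant function $\psi$ such that $\omega=\omega_0+\ddb\psi$ is uniformly equivalent to $\omega_0$ and satisfies $F=0$. Moreover, for all $j\ge0$ and $\varepsilon>0$,
\begin{equation}\label{PsiDecay}
|\nabla^j\psi|_{\omega_0}\le C_{j,\varepsilon}\,y_0^{1-\kappa+\varepsilon}.
\end{equation}
\end{theorem}

\begin{remark}
For specific asymptotic models, related results were proved with the continuity method by Conlon-Deruelle \cite{CD} and Sch\"afer \cite{Sch}. The proof below follows Cao's parabolic method \cite{Cao85} and needs no asymptotic model.
\end{remark}

\subsection{Proof of theorem \ref{ThmFlow}}

Consider the flow
\begin{equation*}
\dot\psi=\log\frac{\omega^m}{\omega_0^m}+X\psi+F_0,\qquad \omega=\omega_0+\ddb\psi,\qquad\psi(0)=0.
\end{equation*}
By standard parabolic theory it has a unique maximal solution on an interval $[0,T)$ with all derivatives bounded on compact subintervals. By uniqueness, $\psi$ is $JX$-invariant. The maximum principle is available for bounded functions because of the bounded geometry.

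Set $y=y_0+X\psi$, $H=Xy$ and $\Box=\partial_t-\Delta-X$. Then $\dot\psi$ is the function $F$ of $\omega$. Differentiating in $t$, and once and twice along $X$, gives
\begin{equation*}
\Box\dot\psi=0,\qquad \Box y=-N,\qquad \Box H=-|\ddb y|_\omega^2 .
\end{equation*}
Hence $0\le H\le\bar H:=\sup Xy_0$. At each time $y$ is proper. Its minimum is attained at a zero of $X$, where $y=y_0$. Thus $y\ge1$.

Let $b=y+\frac N2t+\frac{2(\kappa+1)}{N}\bar H$. Since $|\partial y|^2_\omega=H$,
\begin{equation*}
\Box\, b^{-\kappa}=\kappa\, b^{-\kappa-2}\Big(\frac N2\,b-(\kappa+1)H\Big)\ge0 .
\end{equation*}
Initially $|\dot\psi|=|F_0|\le Cb^{-\kappa}$. Therefore
\begin{equation}\label{PsiDot}
|\dot\psi|\le C(y+t)^{-\kappa}
\end{equation}
on $[0,T)$. As $\kappa>1$ and $y\ge1$, it follows that $|\psi|\le C$.

Along each integral curve of $X$ the function $\psi$ is bounded, and so is its second derivative $X^2\psi=H-Xy_0$. Hence $|X\psi|\le C$. Consequently $\log(\omega^m/\omega_0^m)$ is bounded and $y$ is comparable to $y_0$. Integrating \eqref{PsiDot} again yields
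\begin{equation}\label{PsiSup}
|\psi|\le Cy_0^{1-\kappa}.
\end{equation}

The metric satisfies $\dot\omega=-\Ric(\omega)+\Lie_X\omega$. The Aubin-Yau inequality and the boundedness of $\Lie_X\omega_0$ give $\Box\log\tr_{\omega_0}\omega\le C_1\tr_\omega\omega_0+C$. Furthermore,
\begin{equation*}
\Box\psi=\dot\psi-m+\tr_\omega\omega_0-X\psi\ge\tr_\omega\omega_0-C.
\end{equation*}
So $Q=\log\tr_{\omega_0}\omega-(C_1+1)\psi$ satisfies $\Box Q\le C-\tr_\omega\omega_0$. The bound on the volume ratio implies $\tr_{\omega_0}\omega\le C(\tr_\omega\omega_0)^{m-1}$, and the maximum principle bounds $Q$ from above. Thus $C^{-1}\omega_0\le\omega\le C\omega_0$ on $[0,T)$.

On time intervals of length at most one, the flow of $X$ turns $\omega$ into a solution of the K\"ahler-Ricci flow which is uniformly equivalent to $\omega_0$. The interior estimates of Sherman-Weinkove \cite{SW} bound all derivatives of such a solution. Schauder estimates then bound all derivatives of $\psi$, uniformly in time. Hence $T=\infty$.

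By \eqref{PsiDot}, $\psi$ converges locally smoothly as $t\to\infty$, and the limit satisfies $F=0$. Finally, $y_0$ has bounded gradient, so \eqref{PsiDecay} follows by interpolating in each chart between \eqref{PsiSup} and the bounds on higher derivatives. \qed

\section{Approximate solitons}\label{SecGlue}

\subsection{The set-up}

Let $n\ge2$ and $m=n+1$. Let $f$ be a polynomial on $\C^{n+1}$ with an isolated singularity at the origin. Assume that $f$ has degree $d$ for the action $e^\zeta\cdot z=(e^{b_0\zeta}z_0,\dots,e^{b_n\zeta}z_n)$ with positive rational weights $b_j$. Assume also that $V_0=\{f=0\}$ carries a Ricci-flat K\"ahler cone metric $\ddb r^2$ with $r(e^\zeta\cdot z)=|e^\zeta|\,r(z)$. Then $\sum b_j=d+n$ and $d>2$, see \cite[Section 2]{Sz}. Extend $r$ to a smooth positive function on $\C^{n+1}\setminus\{0\}$ with the same homogeneity.

For an integer $k\ge1$ set
\begin{equation*}
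Y=\{(z,w)\in\C^{n+2}: f(z)=w^k\},\qquad \beta=\frac dk,\qquad N=n+\beta,
\end{equation*}
and give $w$ the weight $\beta$. Let $X$ generate the real flow $\theta\mapsto e^{\theta/2}$. The residue $\Omega$ of $dz\wedge dw/(f-w^k)$ satisfies $\Lie_X|\Omega|^2=N|\Omega|^2$. Two cases will be considered.
\begin{itemize}
\item[(i)] $k=1$ and $M=Y\cong\C^{m}$.
\item[(ii)] $f$ is homogeneous of ordinary degree $k$, where $2\le k\le n$, and $M=K_\Sigma$ is the canonical bundle of the smooth Fano hypersurface $\Sigma=\{f=w^k\}\subset\mathbb P^{n+1}$.
\end{itemize}
In case (ii) all weights equal $\beta=\frac{n}{n+1-k}$. The complement of the zero section in $M$ is $(Y\setminus\{0\})/\Z_{n+2-k}$, so $JX$-invariant functions on $Y$ descend to it. The field $X$ extends to $M$, and $\Omega$ extends without zeros. In both cases $\beta>1$.

The exponent is defined as follows. Let $c_0=1$, $c_j=\frac1{(n+1)\cdots(n+j)}$ and
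\begin{equation*}
I(x)=\sum_{j\ge0}c_jx^j,\qquad P(x)=(N-x)I(x)-N=\sum_{j\ge1}(\beta-j)c_jx^j .
\end{equation*}
The function $x^{-\beta}P(x)$ decreases strictly from $+\infty$ to $-\infty$ on $(0,\infty)$, and $P(N)<0$. So $P$ has a unique positive zero $L$, and $L<N$. Set
\begin{equation*}
a=a(n,\beta)=1-\frac LN\in(0,1).
\end{equation*}

\begin{lemma}\label{LemExp}
\begin{enumerate}
\item $\int_0^L(nL-Nx)x^{n-1}e^{-x}dx=0$.
\item For $a_0\in(0,1)$, one has $a<a_0$ if and only if $a_0I(N(1-a_0))>1$.
\item If $n\to\infty$ and $\beta\to\beta_\infty\in(1,\infty)$, then $a\to1/\beta_\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Integration by parts gives $n\int_0^Lx^{n-1}e^{-x}dx=L^ne^{-L}I(L)$ and shows that the integral in (a) equals $-L^ne^{-L}P(L)$. Part (b) says that $N(1-a_0)<L$ exactly when $P(N(1-a_0))>0$. For (c), fix $\lambda\in(0,1)$. By dominated convergence,
\begin{equation*}
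P(N\lambda)\to\sum_{j\ge1}(\beta_\infty-j)\lambda^j=\frac{\lambda}{1-\lambda}\Big(\beta_\infty-\frac1{1-\lambda}\Big),
\end{equation*}
so $L/N\to1-1/\beta_\infty$.
\end{proof}

\begin{theorem}\label{ThmGeneral}
Let $\kappa_0=(1-a)\min\{n,\frac d2\}$. If $\kappa_0>1+a$, then $M$ carries a complete steady gradient K\"ahler-Ricci soliton with proper potential $y$, with $\nabla y=2X$ and with decay exponent $a$.

If $\kappa_0>2$, then also $|\Ric|\le C\rho^{-1}$ and $R\ge C^{-1}\rho^{-1}$ outside a compact set.
\end{theorem}

The proof takes up the rest of this section. Fix $\mu<\min\{n,\frac d2\}$ such that
\begin{equation*}
\kappa=(1-a)\mu
\end{equation*}
exceeds $1+a$, and exceeds $2$ if $\kappa_0>2$. In particular $\mu>1$.

Two facts about $V=\{f=1\}$ are needed. Here $C^{l,\alpha}_\nu$ denotes the weighted H\"older space of functions of size $r^\nu$.
\begin{itemize}
\item[(V1)] $V$ has an asymptotically conical Calabi-Yau metric $\omega_V=\ddb U$ with $U-r^2\in C^\infty_{2-2\mu}(V)$. Its volume form is the same multiple of the squared residue form as that of the cone. The function $U$ is invariant under $\gamma=e^{2\pi i/\beta}$.
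\item[(V2)] The Laplacian $\Delta_V\colon C^{2,\alpha}_{\nu+2}\to C^{0,\alpha}_\nu$ is surjective for all $\nu>-2n$ outside a discrete set.
\end{itemize}
Indeed, by \cite[Section 2]{Sz}, $V$ has a $\gamma$-invariant K\"ahler potential equal to $r^2$ at infinity, with Ricci potential in $C^\infty_{-d}$. So (V1) is the existence and uniqueness statement of \cite[Theorem 2.1(ii)]{CH}. Fact (V2) is \cite[Theorem 2.11]{CH}. After increasing $\mu$ slightly, it applies to $\nu=2(j-\mu)$ for all integers $1\le j<\mu$.

\subsection{A singular model}

Let $Y_0=V_0\times\C$, equipped with the residue of $dz\wedge dw/f$. On both $Y$ and $Y_0$ put
\begin{equation*}
s=\log r^2(z),\qquad t=\beta^{-1}\log|w|^2,\qquad W=e^{s-t},
\end{equation*}
so that $Xs=Xt=1$. For a $JX$-invariant K\"ahler potential $\Phi$ let
\begin{equation*}
E(\Phi)=\log\frac{(\ddb\Phi)^m}{|\Omega|^2}+X\Phi .
\end{equation*}
Since the cone is Ricci-flat, a potential $\Phi(s,t)$ on $Y_0$ has
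\begin{equation}\label{RealMA}
E(\Phi)=(n-1)\log\Phi_s+\log\det D^2\Phi+\Phi_s+\Phi_t-ns-\beta t+\text{const}.
\end{equation}

This equation can be solved by separation of variables, as in \cite{AC}. Consider
\begin{equation}\label{ODEs}
A'+\Big(\frac{n-1}u-1\Big)A=nL-Nu,\qquad B'+\Big(\frac{n-1}v+1\Big)B=nL+Nv .
\end{equation}
The second equation has a Laurent polynomial solution $B=Nv-nNa+O(v^{-1})$. The first has the entire solution
\begin{equation*}
A(u)=u^{1-n}e^u\int_0^u(nL-Nx)x^{n-1}e^{-x}dx .
\end{equation*}
By lemma \ref{LemExp}(a), $A$ is positive on $(0,L)$ and vanishes at both ends, with $A'(0)=L$ and $A'(L)=-\beta L$. Replacing $N$ by $L<N$ in the integrand shows that $A\le Lu$ on $[0,L]$.

For $0<u<L$ and large $v$, define $s$, $t$ and $\Phi_0$ by
\begin{equation*}
ds=\frac{L-u}{A}du+\frac{L+v}{B}dv,\quad dt=-\frac uAdu+\frac vBdv,\quad d\Phi_0=-\frac{u(L-u)}Adu+\frac{v(L+v)}Bdv .
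\end{equation*}
The Jacobian of $(u,v)\mapsto(s,t)$ is $L(u+v)/AB>0$ and the level sets of $s-t$ are graphs over the $v$-axis. So this map is injective. One checks that $d\Phi_0=p\,ds+q\,dt$, where
\begin{equation*}
p=\frac{uv}L,\qquad q=\frac{(L-u)(L+v)}L,\qquad p+q=v-u+L,
\end{equation*}
and that the Hessian of $\Phi_0$ in the variables $(s,t)$ is
\begin{equation*}
D^2\Phi_0=dp\,ds+dq\,dt=(u+v)\Big(\frac{du^2}A+\frac{dv^2}B\Big).
\end{equation*}
It follows that $\det D^2\Phi_0=AB/L^2$ and
\begin{equation}\label{Hess}
\partial_s^2\Phi_0=\frac{Av^2+Bu^2}{L^2(u+v)},\qquad \partial_t^2\Phi_0=\frac{A(L+v)^2+B(L-u)^2}{L^2(u+v)},\qquad X^2\Phi_0=\frac{A+B}{u+v}.
\end{equation}
The equations \eqref{ODEs} say precisely that the $u$- and $v$-derivatives of \eqref{RealMA} vanish. Normalise $|\Omega|^2$, by the same constant on $Y$ and $Y_0$, so that $E(\Phi_0)=0$ on $Y_0$. Note that
\begin{equation}\label{ModelScal}
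N-X^2\Phi_0=\frac{Nu-A+nNa+O(v^{-1})}{u+v}.
\end{equation}

The exponent $a$ enters through $W$. One has $W=\cA(u)\cB(v)$, where $\cA'/\cA=L/A$ and $\cB'/\cB=L/B$. The function $\cA$ is increasing and extends analytically across $u=0$ with a simple zero. The function $\cA^{-\beta}$ extends analytically across $u=L$ with a simple zero. Since $L/N=1-a$, the function $v^{a-1}\cB$ is analytic in $1/v$ with a positive limit.

\begin{lemma}\label{LemModel}
Fix $C>1$.
\begin{enumerate}
\item For large $t$, $\Phi_0$ extends to an analytic function $\Psi(t,W)$ on $-C\le W\le Ct^{1-a}$. There
\begin{equation*}
u,\qquad v/t,\qquad t^{-a}\Psi_W,\qquad t^{-a}(W\Psi_W)_W
\end{equation*}
are functions of $\log t$ and $t^{a-1}W$ with bounded derivatives of all orders. The last three are bounded below by a positive constant.
\item For large $s$ and $W\ge C^{-1}s^{1-a}$, the function $\Phi_0$ extends smoothly across $w=0$. With $\eta=(s^{a-1}W)^{-\beta}$, the quantities $u$, $v/s$ and $(L-u)/\eta$ are functions of $\log s$ and $\eta$ with bounded derivatives of all orders and positive lower bounds.
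\end{enumerate}
\end{lemma}
\begin{proof}
The $u$-part of $\Phi_0$ is analytic near $[0,L]$. Write $t=t_1(u)+t_2(v)$. Then $t_1$ is analytic near $[0,L)$, and $t_2$ is the sum of $v/N$, a multiple of $\log v$ and an analytic function of $1/v$. The unknowns $u$ and $\hat v=v/t$ solve
\begin{equation*}
\cA(u)\,t^{a-1}\cB(t\hat v)=t^{a-1}W,\qquad t^{-1}\big(t_1(u)+t_2(t\hat v)\big)=1 .
\end{equation*}
As $t\to\infty$, the left hand sides converge to $c\,\cA(u)\hat v^{1-a}$ and $\hat v/N$, with all derivatives in $(u,\hat v,\log t)$. The implicit function theorem gives the claims about $u$ and $v/t$, including small negative values of $u$. The remaining claims in (a) follow from
\begin{equation*}
\Psi_W=\frac{uv}{L\,\cA\cB},\qquad (W\Psi_W)_W=\frac{Av^2+Bu^2}{L^2(u+v)\,\cA\cB}.
\end{equation*}
For (b), argue in the same way with $\cA^{-\beta}$ and $s$, whose $u$-part is analytic near $(0,L]$. Note that $\eta$ is a smooth positive multiple of $|w|^2$.
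\end{proof}

\subsection{Adapted charts}

From now on $s$ is large. On $Y$ define
\begin{equation*}
\tau=s^{a-1}W\in(0,\infty],\qquad \ell^2=s\min\{\tau,1\}.
\end{equation*}
The map $\C\times V\to Y\setminus\{w=0\}$, $(\zeta,z)\mapsto e^\zeta\cdot(z,1)$, is a covering. Its deck transformations shift $\zeta$ by multiples of $2\pi i/\beta$ and act on $V$ by powers of $\gamma$. On this cover $t=\zeta+\bar\zeta$ and $W=r^2|_V$. In particular $W$ has a positive lower bound and $cs^a\le\ell^2\le s$.

Around each point use a chart of the form $(\zeta,x)\mapsto e^\zeta\cdot\iota(x)$, where $\zeta$ and $x$ range over balls of fixed radius in $\C$ and $\C^n$. Put $\xi=\zeta+\bar\zeta$. Invariant functions depend only on $(\xi,x)$, and $X=\partial_\xi$. There are two kinds of charts.

\emph{Inner charts} are used where $\tau\le3$. Here $\iota(x)=(z(x),1)$, where $z(x)$ is a holomorphic chart of $V$ in which $W^{-1}\omega_V$ is uniformly equivalent to the Euclidean metric, with bounded derivatives. Then $\xi=t$, the ratio $t/s$ tends to one, and $\ell^2$ is comparable to $t^aW$.

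\emph{Outer charts} are used where $\tau\ge1$. There $|f|/r^d=W^{-d/2}$ is small. Cover the link of $V_0$, up to the action, by finitely many holomorphic slices $j(z',h)\in\C^{n+1}$ transverse to the action, with $z'\in\C^{n-1}$ and $f(j(z',h))=h$. With $\epsilon=s^{-\beta(1-a)/2}$, evaluated at the centre of the chart, set
\begin{equation*}
\iota(z',\hat w)=\big(j(z',(\epsilon\hat w)^k),\,\epsilon\hat w\big).
\end{equation*}
Then $|\hat w|^2$ is comparable to $\tau^{-\beta}$.

Write $h=\cO(\delta)$ if in each chart, for all $i$ and $l$,
\begin{equation*}
|\partial_\xi^i\partial_x^lh|\le C_{i,l}\,s^{-i}\delta,
\end{equation*}
where $s$ and the weight $\delta$ are evaluated at the centre. Where $1\le\tau\le3$, the two kinds of charts differ by a change of $x$ and a shift of $\xi$ by a function of $x$, both with bounded derivatives. So the notation does not depend on the kind of chart.

Call a potential $\Phi$ \emph{admissible} if in each chart
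\begin{equation*}
\Phi=\varphi(\xi)+\cO(\ell^2),\qquad \varphi''=N+\cO(s^{-1}),\qquad \ddb_x\Phi\ge c\,\ell^2\,\ddb|x|^2 .
\end{equation*}
In the coordinates $(\zeta,\ell x)$, the form $\ddb\Phi$ is then uniformly equivalent to the Euclidean metric. Since $\ell^2\le s$, its derivatives of order $l$ are bounded by $C_l\ell^{-l}$. In particular
\begin{equation}\label{CurvUpper}
|\Rm(\ddb\Phi)|\le C\ell^{-2}\le Cs^{-a},\qquad |\ddb X\Phi|\le Cs^{-1}.
\end{equation}

\begin{lemma}\label{LemPert}
Let $\Phi$ be admissible and $h=\cO(\delta\ell^2)$, where $\delta\to0$ uniformly as $s\to\infty$. Then $\Phi+h$ is admissible and
\begin{equation*}
E(\Phi+h)=E(\Phi)+\tr_{\ddb_x\Phi}\ddb_xh+\cO(\delta^2+\delta\ell^2/s)=E(\Phi)+\cO(\delta).
\end{equation*}
\end{lemma}
\begin{proof}
Admissibility is clear. With indices referring to $x$, and up to terms independent of $\Phi$,
\begin{equation*}
E(\Phi)=\log\det(\Phi_{j\bar l})+\log\big(\Phi_{\xi\xi}-\Phi^{j\bar l}\Phi_{\xi j}\Phi_{\xi\bar l}\big)+\Phi_\xi .
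\end{equation*}
The first term changes by the trace plus $\cO(\delta^2)$. The second changes by $\cO(\delta\ell^2/s^2)$ and the third by $\cO(\delta\ell^2/s)$.
\end{proof}

\subsection{Resolving the singular set}

\begin{lemma}\label{LemOuter}
The potential $\Phi^{\mathrm{out}}=\Phi_0(s,t)$ on $Y\cap\{\tau\ge1\}$ is admissible, and $E(\Phi^{\mathrm{out}})=\cO(s^{-\kappa})$.
\end{lemma}
\begin{proof}
Consider first $Y_0$, in the chart obtained by replacing $(\epsilon\hat w)^k$ with $0$. There $s=\xi+K(z')$ with $\ddb K>0$, and $t=\xi+\beta^{-1}\log|\epsilon\hat w|^2$. By lemma \ref{LemModel}(b), $p=\cO(s)$ and $q=|\hat w|^2\cO(s)$. So the $x$-derivatives of $\Phi_0$ are $\cO(s)$. By \eqref{ModelScal}, $X^2\Phi_0=N+\cO(s^{-1})$.

The form $\ddb_x\Phi_0$ is the sum of $p\,\ddb K$ and the Hermitian form $D^2\Phi_0$ evaluated on $\partial K$ and $d\hat w/(\beta\hat w)$. The latter is nonnegative, and it is at least
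\begin{equation*}
\tfrac12\,\partial_t^2\Phi_0\,\Big|\frac{d\hat w}{\beta\hat w}\Big|^2-\partial_s^2\Phi_0\,|\partial K|^2 .
\end{equation*}
By \eqref{Hess} and lemma \ref{LemModel}(b), $p\ge cs$, $\partial_t^2\Phi_0\ge cs|\hat w|^2$ and $\partial_s^2\Phi_0\le Cs$. A convex combination of the two lower bounds gives $\ddb_x\Phi_0\ge cs\,\ddb|x|^2$. Thus $\Phi_0$ is admissible on $Y_0$.

Passing to the chart of $Y$ leaves $t$ unchanged, changes $s$ by $\cO(\epsilon^k)$ and multiplies $|\Omega|^2$ by $1+\cO(\epsilon^k)$. The potential therefore changes by $\cO(\epsilon^ks)$. Since $\epsilon^k=s^{-(1-a)d/2}\le s^{-\kappa}$, lemma \ref{LemPert} completes the proof.
\end{proof}

Fix a cut-off function $\chi=\chi(\tau)$ which equals one for $\tau\le1$ and zero for $\tau\ge2$.

\begin{proposition}\label{PropInner}
On $Y\cap\{\tau\le3\}$ there is an admissible potential
\begin{equation*}
\Phi^{\mathrm{in}}=\Psi(t,U)+\cO(\ell^2\tau W^{-\mu})\qquad\text{with}\qquad E(\Phi^{\mathrm{in}})=\cO(s^{-\kappa}).
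\end{equation*}
\end{proposition}
\begin{proof}
Let $\Phi_1=\Psi(t,U)$ and $G=|\partial U|^2_{\omega_V}$. On the cone $|\partial r^2|^2=r^2$. In rescaled holomorphic charts $V$ differs from $V_0$ by $\cO(W^{-d/2})$. Hence (V1) gives
\begin{equation*}
U-W=\cO(W^{1-\mu}),\qquad G-U=\cO(W^{1-\mu}).
\end{equation*}
By lemma \ref{LemModel}(a) and \eqref{ModelScal}, the derivatives of $\Psi$ at $(t,U)$ satisfy
\begin{equation*}
\Psi_W=\cO(t^a),\quad\Psi_{WW}=\cO(t^{2a-1}),\quad\Psi_{tW}=\cO(t^{a-1}),\quad\Psi_{tt}=N+\cO(t^{-1}).
\end{equation*}
The eigenvalues of $\ddb_x\Phi_1$ with respect to $\omega_V$ are $\Psi_W$ and $\Psi_W+G\Psi_{WW}$. The latter differs from $(W\Psi_W)_W$ by $o(t^a)$, so both are at least $ct^a$. Thus $\Phi_1$ is admissible, with $\varphi=\Psi(t,0)$.

On the cover, $|\Omega|^2$ is a constant multiple of $e^{Nt}\,i\,d\zeta\wedge d\bar\zeta\wedge\omega_V^n$. Therefore
\begin{equation*}
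e^{E(\Phi_1)}=c\,e^{\Psi_t-Nt}\,\Psi_W^{n-1}\Big[\Psi_{tt}\Psi_W+G\big(\Psi_{tt}\Psi_{WW}-\Psi_{tW}^2\big)\Big].
\end{equation*}
The same formula holds on $Y_0$, with the same constant and with $G=U=W$. There it equals one. By analyticity this identity for $\Psi$ persists for negative values of its second argument. Dividing by it,
\begin{equation*}
e^{E(\Phi_1)}=1+(G-U)\,\frac{\Psi_{tt}\Psi_{WW}-\Psi_{tW}^2}{\Psi_{tt}(\Psi_W+U\Psi_{WW})-U\Psi_{tW}^2}=1+\cO(t^{a-1}W^{1-\mu}).
\end{equation*}
That is, $E(\Phi_1)=\cO(\tau W^{-\mu})$.

The error is now improved by an iteration similar to \cite[Lemma 2.12]{CH}. Put $\delta_j=\tau^jW^{-\mu}$ and note that $\delta_j\le C\delta_1\le Cs^{a-1}$ for $j\geq1$. Suppose that $1\le j<\mu$ and that
\begin{equation*}
\Phi_j=\Phi_1+\cO(\ell^2\delta_1),\qquad E(\Phi_j)=\cO(\delta_j).
\end{equation*}
Let $\lambda(t)=\Psi_W(t,0)$, which is comparable to $t^a$. Then
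\begin{equation}\label{Leading}
\ddb_x\Phi_j=\lambda(t)\,\omega_V+\cO(\tau\ell^2).
\end{equation}
For each large $t$, the function $S=-\lambda\chi E(\Phi_j)$ is smooth and compactly supported on $V$. Every seminorm of $\partial_t^iS$ in $C^\infty_{2(j-\mu)}(V)$ is bounded by a multiple of $t^{a-j(1-a)-i}$.

By (V2), $\Delta_V$ has a bounded right inverse for this weight. Averaging over the finite group generated by $\gamma$ makes it equivariant. Let $h$ be the image of $S$ under this right inverse. It commutes with $\partial_t$, so local Schauder estimates give
\begin{equation*}
\Delta_Vh=S,\qquad h=\cO\big(t^{a-j(1-a)}W^{j+1-\mu}\big)=\cO(\ell^2\delta_j)\quad\text{on }\{\tau\le3\},
\end{equation*}
and $h$ descends to $Y$. Set $\Phi_{j+1}=\Phi_j+h$. By lemma \ref{LemPert} and \eqref{Leading},
\begin{equation*}
E(\Phi_{j+1})=(1-\chi)E(\Phi_j)+\cO(\tau\delta_j+\delta_j^2)=\cO(\delta_{j+1}),
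\end{equation*}
because $\tau\ge1$ on the support of $1-\chi$ and $\delta_j\le C\tau$.

After finitely many steps $j\ge\mu$. Then $\delta_j\le C\tau^\mu W^{-\mu}=Cs^{-\kappa}$, and one may take $\Phi^{\mathrm{in}}=\Phi_j$.
\end{proof}

Where $1\le\tau\le3$, the function $W$ is comparable to $s^{1-a}$ and $\Phi^{\mathrm{out}}=\Psi(t,W)$. Hence $\Phi^{\mathrm{in}}-\Phi^{\mathrm{out}}=\cO(\ell^2W^{-\mu})=\cO(\ell^2s^{-\kappa})$ there. By lemma \ref{LemPert},
\begin{equation}\label{Glued}
\Phi=\chi\,\Phi^{\mathrm{in}}+(1-\chi)\,\Phi^{\mathrm{out}}\quad\text{is admissible and}\quad E(\Phi)=\cO(s^{-\kappa}).
\end{equation}

\subsection{Proof of theorem \ref{ThmGeneral}}

\emph{Existence.} Since $X^2\Phi\to N$ uniformly, $X\Phi\sim Ns$ and $\Phi\sim Ns^2/2$. On the other hand, $M$ has a $JX$-invariant K\"ahler form with a potential of size $O(s)$ on the end. In case (i) take $\log(1+|z|^2)$. In case (ii) take $\log|\nu|^2+\log(1+|\nu|^2)$, where $|\nu|$ is a Hermitian norm of negative curvature on $K_\Sigma$.

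Add a large constant to this potential and take its regularised maximum with $\Phi$. This gives a $JX$-invariant K\"ahler form $\omega_0$ on $M$ which equals $\ddb\Phi$ outside a compact set. Applying $X$ to its potential gives a smooth proper moment map $y_0$, equal to $X\Phi$ at infinity. Adding a constant to $y_0$ and rescaling $|\Omega|^2$ arranges $y_0\ge1$ without changing $F_0$.

The coordinates $(\zeta,\ell x)$ show that $(M,\omega_0,X)$ has bounded geometry. By \eqref{Glued}, $F_0$ satisfies the hypotheses of theorem \ref{ThmFlow}. This yields a complete steady soliton $\omega=\omega_0+\ddb\psi$ with proper potential $y=y_0+X\psi$.

\emph{The exponent.} The gradient of $s$ and the field $X$ are bounded, and $Xs=1$. So the distance $\rho$ is comparable to $s$. Since $\kappa>1+a$, estimate \eqref{PsiDecay} shows that the curvature tensors of $\omega$ and $\omega_0$ differ by $o(s^{-a})$. Together with \eqref{CurvUpper} this gives $|\Rm|\le C\rho^{-a}$.

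By \cite{Mil}, $V$ is simply connected and has nontrivial $n$-th homology. Hence the complete metric $\omega_V$ is not flat. Choose $z_*\in V$ where its curvature does not vanish. Near $z_*$,
\begin{equation*}
\Phi=\Psi(t,0)+\lambda(t)U+\cO(t^{2a-1}).
\end{equation*}
In the coordinates $(\zeta',z)$, where $\zeta=t_0/2+\lambda(t_0)^{1/2}\zeta'$, it follows that
\begin{equation*}
\lambda(t_0)^{-1}\omega_0\to N\,i\,d\zeta'\wedge d\bar\zeta'+\omega_V
\end{equation*}
locally smoothly as $t_0\to\infty$. Therefore $|\Rm(\omega)|\ge c\rho^{-a}$ far out along the $X$-orbit of $(z_*,1)$. This orbit meets every large distance sphere, so the decay exponent is $a$.

\emph{The Ricci curvature.} Let $\kappa>2$. Then all derivatives of $\psi$ are $o(s^{-1})$. The Ricci form is $\ddb(X\Phi+X\psi)$, so \eqref{CurvUpper} gives $|\Ric|\le C\rho^{-1}$.

The potential $\Phi$ differs from $\Psi(t,U)$ on the inner region, and from $\Phi^{\mathrm{out}}$ on the outer region, by $\cO(s^{a-1}\ell^2)$. Hence $Xy$ equals the model quantity $X^2\Phi_0$ up to $o(s^{-1})$, evaluated at parameters with $-o(1)\le u\le L$ and $v\sim Ns$. Since $A\le Lu\le Nu$ on $[0,L]$, equations \eqref{Scalar} and \eqref{ModelScal} give $R\ge c\rho^{-1}$. \qed

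\section{Applications}\label{SecApp}

Let $2\le l\le n$. The Fermat hypersurface $\{z_0^l+\dots+z_n^l=0\}\subset\mathbb P^n$ is K\"ahler-Einstein, see \cite{Tian} and \cite{AGP}. By the Calabi ansatz, $f=z_0^l+\dots+z_n^l$ therefore satisfies the assumptions of section \ref{SecGlue}, with
\begin{equation*}
b_j=\frac n{n+1-l},\qquad d=\frac{nl}{n+1-l}.
\end{equation*}

\subsection{Canonical bundles of Fermat hypersurfaces}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Fix $a_*\in(0,1)$. Let $n\to\infty$ and choose $k=l$ with $k/n\to1-a_*$. In case (ii), $\Sigma$ is a Fermat hypersurface and $\beta=\frac n{n+1-k}\to\frac1{a_*}$. By lemma \ref{LemExp}(c), $a\to a_*$. Since $d=k\beta\to\infty$, also $\kappa_0\to\infty$. So theorem \ref{ThmGeneral} applies for all large $n$.
\end{proof}

\begin{remark}
As $\kappa_0>2$ for large $n$, a dense set of exponents is realised by solitons whose Ricci curvature decays linearly.
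\end{remark}

\subsection{Solitons on $\C^m$}

\begin{proof}[Proof of Theorems \ref{ThmB} and \ref{ThmC}]
Both families below belong to case (i), so $\beta=d$. Both satisfy $d\ge2n$ and $N\ge n(n+1)$. The second inequality gives
\begin{equation*}
I\Big(\frac{3N}4\Big)>1+\frac{3n}4+\frac{9n^2(n+1)}{16(n+2)}\ge1+\frac32+\frac{27}{16}>4 .
\end{equation*}
By lemma \ref{LemExp}(b), $a<\frac14$. Hence $\kappa_0>\frac{3n}4>1+a$, and $\kappa_0>2$ if $n\ge3$. Thus theorem \ref{ThmGeneral} applies.

For the first family let $n=2$ and $f=z_0z_1+z_2^j$ with $j\ge2$. Then $V_0=\C^2/\Z_j$ is a flat cone, the weights are $(j,j,2)$, and $d=2j$. Since $I$ is unbounded, lemma \ref{LemExp}(b) shows that $a(2,2j)\to0$ as $j\to\infty$. This gives the sequence on $\C^3$.

For the second family let $n=m-1$ and take the Fermat polynomial of degree $l=n$. Then $d=n^2$ and all weights are equal. After rescaling the metric, $\nabla y$ is the Euler vector field. For $m\ge4$ one has $\kappa_0>2$, which proves Theorem \ref{ThmC}.
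\end{proof}

\end{document}
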